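# A short proof of Obus's lifting theorem and of the generalized Oort conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Obus proved that a non-abelian local $\mathbb Z/p^n\rtimes\mathbb Z/m$-extension with vanishing KGB obstruction lifts to characteristic zero, provided that it has no essential ramification and that certain "isolated differential data" exist. We give a short proof that needs neither proviso. We reduce lifting to a congruence for power sums of Teichmüller representatives in Fontaine's ring, and solve the congruence by a dimension count. This proves Obus's generalization of the Oort conjecture.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A *local $\Gamma$-extension* is a Galois extension $k[[z]]/k[[s]]$ with group $\Gamma$. It *lifts* if it is the reduction of a $\Gamma$-extension $R[[Z]]/R[[S]]$, where $R$ is a discrete valuation ring of characteristic zero with residue field $k$.

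Throughout, $\Gamma=\mathbb Z/p^n\rtimes\mathbb Z/m$ with $n\ge1$ and $p\nmid m$, and $u_1<\dots<u_n$ are the upper ramification breaks of the $\mathbb Z/p^n$-subextension. For non-abelian $\Gamma$, the KGB obstruction to lifting [CGH] vanishes if and only if $u_1\equiv-1\pmod m$ [Ob12, Proposition 5.9].

### Previous results

Cyclic extensions lift. This is the Oort conjecture, proved by Obus–Wewers [OW14] and Pop [Po]. Obus conjectured that for every $\Gamma$ as above, the KGB obstruction is the only obstruction [Ob17, Conjecture 1.9]. The case $n=1$ is due to Bouw, Wewers and Zapponi [BW, BWZ]. The main theorem of [Ob17] is the following.

**Obus's theorem** [Ob17, Theorem 1.14]. *A non-abelian local $\Gamma$-extension lifts if:*

1. *its KGB obstruction vanishes;*
2. *it has no essential ramification, that is, $u_1<mp$ and $u_i<pu_{i-1}+mp$ for $i>1$;*
3. *for $1<i\le n$, the quadruple $(p,m,u_{i-1},N_i)$ satisfies the isolated differential data criterion, where $N_i=(p-1)u_{i-1}$ if $u_i=pu_{i-1}$, and $N_i=(p-1)u_{i-1}-m$ otherwise.*

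Condition 3 asks for an infinitesimally rigid solution of a certain equation for differential forms. We will not need its definition. Obus's proof uses Hurwitz trees for $n=1$, Kato's Swan conductors, a rigid-analytic minimum principle [OW16], and a long successive approximation of branch points placed at two different radii.

For dihedral groups $D_{p^n}$ of order $2p^n$, with $p$ odd and $n>1$, all local extensions were known to lift for $D_9$ [Ob17], for $D_{25}$ and $D_{27}$ [DDKOT], and recently for all $D_{p^2}$, by Kalita and Ray [KR]. The last paper also treats some families with larger $n$. These works build on Obus's method, and I know of no other proof of his theorem. A counterexample to the conjecture proposed in [KT] was refuted by Dang and Vasiu [DV].

### What is new

**Theorem 1.** *Every local $\mathbb Z/p^n\rtimes\mathbb Z/m$-extension with $u_1\equiv-1\pmod m$ lifts over a finite extension of $W(k)$.*

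This contains Obus's theorem, with hypotheses 2 and 3 removed, and proves all non-cyclic cases of his conjecture. The proof allows $m=1$, so it also reproves the Oort conjecture for $\mathbb Z/p^n$.

For $D_{p^n}$ with $p$ odd, $u_1$ is always odd (§2.1). Hence:

**Corollary.** *For $p$ odd and every $n$, every local $D_{p^n}$-extension lifts.*

The proof uses no earlier lifting theorem and no lemma of [Ob17]. Its background is Artin–Schreier–Witt theory, the Cartier operator, the basic properties of tilting, and standard commutative algebra and curve theory. It has three steps.

- We solve a congruence modulo $p^n$ for the tilted branch points, one power of $p$ at a time (§§3–4). One dimension count handles every stage, including the first.
- We show that the congruence gives a Kummer extension with the prescribed residue field (§5).
- We obtain good reduction by comparing genera (§6).

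The saving comes from letting all branch points and coefficients vary at once. Unlike Obus, we never determine the radii of the branch points.

**Sources of ideas.** Adding branch points level by level, with consecutive levels related by the Cartier operator, comes from [OW14, Ob17]. Section 5 adapts known techniques: the Artin–Hasse splitting functions of Dwork, Matsuda [Ma] and Pulita [Pu], and the comparison of Kummer and Artin–Schreier–Witt theory in explicit reciprocity laws [Ab]. Lemma 3 is standard, and a similar lemma replaces a Jacobian condition in [KR]. The genus comparison is the global form of the different criterion of Kato and Green–Matignon [GM].

## 2. Setup

We write $\varphi$ for the Frobenius on Witt vectors and $[\,\cdot\,]$ for the Teichmüller map. Fix an extension as in Theorem 1.

### 2.1. The given extension

The fixed field of $\mathbb Z/p^n$ is $k((t))$, where $t^m=s$. By Artin–Schreier–Witt theory, $k((z))/k((t))$ is obtained by solving $y-\varphi y=f$ for some $f\in W_n(k((t)))$. Every class modulo the image of $1-\varphi$ has a unique representative that is a finite sum
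$$f=\sum_{q\ge1,\ p\nmid q}c_q[t]^{-q},\qquad c_q\in W_n(k);$$
see [KW, §3]. We take $f$ in this form. The breaks are then
$$u_i=\max\{\,qp^j : j\ge 0,\ p^jc_q\not\equiv0 \bmod p^i\,\}.$$
For a single term of $f$ this is the classical break formula [Ga, Theorem 1.1]. Different terms have different highest breaks, so the highest break of their sum is the maximum.

Let $\mathcal F/k(t)$ be the extension defined by the same equation $y-\varphi y=f$. It is cyclic of degree $p^n$ and unramified outside $t=0$. At $t=0$ it is totally ramified, with completion $k((z))$.

Let $\zeta\in k$ be a primitive $m$-th root of unity. Since $k((z))/k((s))$ is Galois, the substitution $t\mapsto\zeta t$ multiplies the class of $f$ by some $a\in(\mathbb Z/p^n)^\times$. By uniqueness, $\zeta^{-q}=a\bmod p$ whenever $c_q\ne0$. (For a dihedral group with $p$ odd, $\zeta=-1$ and $a=-1$, so $u_1$ is automatically odd.) Taking $q=u_1\equiv-1\pmod m$ gives $\zeta=a\bmod p$. Therefore
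$$m\mid p-1,\qquad\text{and}\qquad c_q=0\ \text{ unless }\ q\equiv-1\pmod m .$$
From now on, $\zeta$ runs over the $m$-th roots of unity in $\mathbb Z_p$.

Lift each $c_q$ to $W(k)$, lifting $0$ to $0$. Define
$$\lambda_0=0,\qquad \lambda_{qp^j}=qp^j\varphi^j(c_q)\quad(p\nmid q,\ j\ge0).$$
Then $\lambda_q=0$ unless $q\equiv-1\pmod m$, and
$$\lambda_{pq}=p\,\varphi(\lambda_q),\qquad u_i=\max\{q:\lambda_q\not\equiv0\bmod p^i\}\quad(1\le i\le n).\tag{1}$$
Put $d_0=0$ and $d_i=(u_i+1)/m$ for $1\le i\le n$. These are increasing integers.

### 2.2. Tilting

We use the following standard facts [Fo, §1], [Sch, §3]. Let $\mathbf L$ be a complete algebraically closed non-archimedean field of characteristic $0$ and residue characteristic $p$.

- The tilt $\mathcal O_{\mathbf L}^\flat=\varprojlim_{x\mapsto x^p}\mathcal O_{\mathbf L}$ is a complete rank-one valuation ring of characteristic $p$, with algebraically closed fraction field.
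- Projection to the first coordinate, $x\mapsto x^\sharp$, is multiplicative, preserves absolute values, and identifies the residue fields.
- The map $\theta:W(\mathcal O_{\mathbf L}^\flat)\to\mathcal O_{\mathbf L}$, $\sum p^i[w_i]\mapsto\sum p^iw_i^\sharp$, is a ring homomorphism.

These constructions are functorial in $\mathbf L$.

Let $\mathbf C$ be the completed algebraic closure of $W(k)[1/p]$, and put $A=\mathcal O_{\mathbf C}^\flat$. The ring $A$ contains its residue field $k$. A bar denotes reduction modulo the maximal ideal, and also the induced map $W(A)\to W(k)$. This should not be confused with reduction modulo $p$, which is the map $W(A)\to A$.

Choose a compatible system $\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in A$ of primitive $p$-power roots of unity. Put
$$\pi=\varepsilon^{1/p}-1,\qquad \mu=[\varepsilon]-1,\qquad \mu_1=\varphi^{-1}(\mu),\qquad \xi=\mu/\mu_1=\sum_{j=0}^{p-1}[\varepsilon^{1/p}]^j .$$
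Then $0\ne\pi\in\mathfrak m_A$. Modulo $p$, the elements $\mu,\mu_1,\xi$ become $\pi^p,\pi,\pi^{p-1}$. In particular, $\mu$ and $\mu_1$ are non-zero-divisors modulo every power of $p$. Also $\bar\mu=\bar\mu_1=0$ and $\bar\xi=p$.

### 2.3. Series and the Cartier operator

For a $\mathbb Z_p$-algebra $D$, put $M(D)=s^{-1}D[[s^{-1}]]$, where $s=t^m$. We write its elements as
$$\omega=\sum_q\omega_q\,t^{-q-1},\qquad q=m-1,\ 2m-1,\ \dots,$$
and set $\omega_q=0$ for other $q$. Two examples are $\lambda=\sum\lambda_qt^{-q-1}\in M(W(k))$ and, for $x\in D$,
$$\ell(x)=\sum_{\zeta}\frac{\zeta}{t-\zeta x}=\frac{mx^{m-1}}{s-x^m}=m\sum_{q\equiv -1\ (m)}x^qt^{-q-1}.$$

For $h\in D[s]$ monic of degree $d$, put
$$M_h(D)=\{\omega\in M(D):h\omega\in D[s]\}=\{P/h: P\in D[s],\ \deg P<d\}.$$
Taking the first $d$ coefficients is an isomorphism $M_h(D)\cong D^d$. So there is a $D$-linear projection $\mathrm{pr}_h:M(D)\to M_h(D)$ that preserves the first $d$ coefficients. It commutes with change of rings, and for $h=s^d$ it is truncation.

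If $D$ is a perfect ring of characteristic $p$, or the Witt ring of one, define
$$\mathcal C\omega=\sum_q\varphi^{-1}(\omega_{pq})\,t^{-q-1}.$$
This operator is $\varphi^{-1}$-semilinear. It fixes $\ell(x)$ in characteristic $p$, and it fixes $\ell([x])$ over a Witt ring. By (1),
$$\mathcal C\lambda=p\lambda.$$

Over an algebraically closed field of characteristic $p$, $\mathcal C$ is the usual Cartier operator on the form $\omega\,dt$. It acts on partial fractions by
$$\frac{c}{(t-x)^{j+1}}\longmapsto\begin{cases}\dfrac{c^{1/p}}{(t-x)^{j/p+1}}&\text{if }p\mid j,\\[2mm] 0&\text{if }p\nmid j.\end{cases}\tag{2}$$
For $D=k$ or $D=A$, applying (2) over $\operatorname{Frac}D$ gives two facts.

**(C1)** $\mathcal C$ preserves $M_h(D)$, since it does not increase pole orders.

**(C2)** If $h=\prod_j(s-x_j^m)$, every $\eta\in M_h(D)$ with $\mathcal C\eta=\eta$ is an $\mathbb F_p$-linear combination of the $\ell(x_j)$. Indeed, $\eta$ has only simple poles, with residues in $\mathbb F_p$. As $\eta$ is a function of $t^m$, its residue at $\zeta x$ is $\zeta$ times its residue at $x$.

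We can now state the congruence to be solved.

**Proposition 2.** *There are $x_1,\dots,x_{d_n}\in\mathfrak m_A$, integers $a_1,\dots,a_{d_n}$, and $\Lambda\in M(W(A))$ such that $p^i\mid a_j$ whenever $j>d_i$, and*
$$\sum_j a_j\,\ell([x_j])\equiv\mu\Lambda\pmod{p^n},\qquad\bar\Lambda=\lambda .$$

Up to a small perturbation, the points $\zeta x_j^\sharp$ will be the branch points of the lift.

## 3. The dimension count

**Lemma 3.** *Let $Q_1,\dots,Q_l\in A[X_1,\dots,X_N]$, and let $V\subset k^N$ be the common zero set of the $\bar Q_i$. If $\dim V\le N-l$, then every point of $V$ is the reduction of a common zero of the $Q_i$ in $A^N$.*

*Proof.* Translate the point to the origin. After adding $N-l$ general linear forms over $k$ to the list, we may assume that $l=N$ and that the origin is isolated in $V$.

The nonzero coefficients of the $Q_i-\bar Q_i$ lie in $\mathfrak m_A$. Replace them by independent variables $Y_1,\dots,Y_r$. This gives polynomials $\tilde Q_i$ over $D=k[[Y_1,\dots,Y_r]]$ and a local homomorphism $D\to A$ taking $\tilde Q_i$ to $Q_i$. Put
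$$D'=D[[X_1,\dots,X_N]]/(\tilde Q_1,\dots,\tilde Q_N).$$
Since the origin is isolated, $D'/\mathfrak m_DD'$ is finite over $k$. By completeness, $D'$ is finite over $D$. Krull's height theorem gives $\dim D'\ge r$, so $D\to D'$ is injective.

As $\operatorname{Frac}A$ is algebraically closed, $D\to A$ therefore extends to $D'\to\operatorname{Frac}A$. The image is integral over $A$, so it lies in $A$. The preimage of $\mathfrak m_A$ is a prime over $\mathfrak m_D$, so it is the maximal ideal of $D'$. The images of the $X_i$ form the required zero. ∎

The next lemma is the heart of the proof.

**Lemma 4.** *Let $d,e\ge0$. Let $h\in A[s]$ be monic with $\bar h=s^d$, and let $\kappa\in M_h(A)$. If $d>0$, assume that the coefficient of $s^{-d}$ in $\bar\kappa$ is nonzero. Let $\omega^0\in M_{s^{d+e}}(k)$ satisfy $\mathcal C\omega^0=\bar\kappa$.*

*Then there are a monic $g\in A[s]$ with $\bar g=s^e$ and an $\omega\in M_{gh}(A)$ with $\bar\omega=\omega^0$ such that*
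$$\mathcal C\omega-\pi^{p-1}\omega=\kappa.\tag{3}$$

*Proof.* Write $\omega=P/(gh)$, with $g$ monic of degree $e$ and $\deg P<d+e$. There are $d+2e$ unknown coefficients, and each $\omega_q$ is a polynomial in them over $A$. By (C1), both sides of (3) lie in $M_{gh}(A)$. So (3) is equivalent to the $d+e$ polynomial equations
$$\omega_{pq}=(\pi^{p-1}\omega_q+\kappa_q)^p,\qquad q=m-1,\ 2m-1,\ \dots,\ (d+e)m-1 .$$
For the same reason, the reduced equations define
$$V=\{(g,\omega): g\in k[s]\text{ monic of degree }e,\ \ \omega\in M_{s^dg}(k),\ \ \mathcal C\omega=\bar\kappa\}.$$
This set contains $(s^e,\omega^0)$. By Lemma 3, it suffices to prove $\dim V\le e$.

The polynomials $g$ with exactly $r$ distinct nonzero roots form a constructible set of dimension at most $r$. Fix such a $g$, and suppose the fibre of $V$ over it is nonempty. The fibre is a coset of the kernel of $\mathcal C$ on the $(d+e)$-dimensional space $M_{s^dg}(k)$. We exhibit $r+d$ elements in the image of $\mathcal C$ on this space.

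- For each nonzero root of $g$, choose an $m$-th root $x$ of it. Then $\ell(x)=\mathcal C\ell(x)$ lies in the image.
- Suppose $d>0$, and put $u=md-1$. Then $\bar\kappa$ has a pole of order $u+1$ at $t=0$. By (2), any $\omega$ in the fibre has a pole of order at least $pu+1$ there, so $t^{pu+1}$ divides $s^dg$. Hence, for $q=m-1,2m-1,\dots,u$, the element $t^{-pq-1}$ lies in $M_{s^dg}(k)$. Its image is $t^{-q-1}$. Thus $s^{-1},\dots,s^{-d}$ lie in the image.

These $r+d$ elements are linearly independent, as their poles show. Since $k$ is perfect, rank–nullity applies to $\mathcal C$. The fibre therefore has dimension at most $(d+e)-(r+d)=e-r$. Hence $\dim V\le e$. ∎

## 4. Proof of Proposition 2

We prove the statement with $n$ replaced by $i$, by induction on $i=0,\dots,n$. For $i=0$, take the empty sum and $\Lambda=\lambda$.

Suppose that $\Omega=\sum_{j\le d_i}a_j\ell([x_j])$ is a solution for some $i<n$. Put
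$$d=d_i,\qquad e=d_{i+1}-d_i,\qquad H=\prod_{j\le d}(s-[x_j]^m),\qquad h=H\bmod p .$$
Then $\Omega\in M_H(W(A))$ and $\bar H=s^d$. Applying $\mathrm{pr}_H$ to the congruence for $\Omega$, we can write
$$\Omega=\mu\Lambda'+p^i\Psi,\qquad\Lambda',\Psi\in M_H(W(A)),\tag{4}$$
where $\bar\Lambda'$ is the sum of the first $d$ terms of $\lambda$. By (1), we have $\lambda-\bar\Lambda'=p^i\rho$ for some $\rho\in M(W(k))$, and
$$\omega^0:=\rho\bmod p\ \in\ M_{s^{d+e}}(k).$$

**The hypotheses of Lemma 4.** Since $\mathcal C\Omega=\Omega$, equation (4) gives
$$\mu_1(\xi\Lambda'-\mathcal C\Lambda')=p^i(\mathcal C\Psi-\Psi).$$
As $\mu_1$ is a non-zero-divisor modulo $p^i$, the series $\xi\Lambda'-\mathcal C\Lambda'$ is divisible by $p^i$. Put
$$\kappa=p^{-i}(\xi\Lambda'-\mathcal C\Lambda')\bmod p,\qquad\psi=\Psi\bmod p .$$
Then $\psi\in M_h(A)$ and
$$\pi\kappa=\mathcal C\psi-\psi.\tag{5}$$
By (C1), $\pi h\kappa$ is a polynomial. Hence so is $h\kappa$, that is, $\kappa\in M_h(A)$.

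Since $\bar\xi=p$ and $\mathcal C\lambda=p\lambda$, we have
$$\overline{\xi\Lambda'-\mathcal C\Lambda'}=(p-\mathcal C)(\lambda-p^i\rho)=p^i(\mathcal C\rho-p\rho).$$
Thus $\bar\kappa=\mathcal C\omega^0$. If $i>0$, the coefficient of $s^{-d}=t^{-u_i-1}$ in $\mathcal C\rho$ is
$$\varphi^{-1}(\lambda_{pu_i})/p^i=\lambda_{u_i}/p^{i-1},$$
which is nonzero modulo $p$ by (1). So Lemma 4 applies and provides $g$ and $\omega$.

**The new solution.** Factor $g=\prod_{d<j\le d+e}(s-x_j^m)$. The new $x_j$ lie in $\mathfrak m_A$ because $\bar g=s^e$. By (3) and (5), the element $\eta=\pi^p\omega-\psi$ of $M_{gh}(A)$ satisfies
$$\mathcal C\eta-\eta=\pi(\mathcal C\omega-\pi^{p-1}\omega)-\pi\kappa=0 .$$
By (C2), $\eta=\sum_{j\le d+e}a_j'\ell(x_j)$ for some integers $a_j'$.

Lift $\omega$ to $\tilde\omega\in M(W(A))$ by setting $\tilde\omega_q=\rho_q+[\omega_q-\omega^0_q]$. The image of $\tilde\omega$ in $M(W(k))$ is $\rho$. Since $\psi+\eta=\pi^p\omega$, equation (4) gives
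$$\Omega+p^i\sum_{j\le d+e}a_j'\,\ell([x_j])\equiv\mu\,(\Lambda'+p^i\tilde\omega)\pmod{p^{i+1}} .$$
The image of $\Lambda'+p^i\tilde\omega$ in $M(W(k))$ is $\bar\Lambda'+p^i\rho=\lambda$. The new coefficients are multiples of $p^i$, and the old ones have changed by multiples of $p^i$. So the divisibility conditions hold, and the induction is complete. ∎

## 5. From the congruence to a Kummer extension

Let $L$ be the completion of $\mathbf C(T)$ for the Gauss norm. Its residue field is $k(t)$, with $T$ reducing to $t$.

**Proposition 5.** *Let $(x_\alpha)$ be a finite family in $\mathfrak m_A$, and let $b_\alpha\in\mathbb Z$. Suppose that for each $q\geq 1$ prime to $p$ there is $\Lambda_q\in W(A)$ with*
$$\sum_\alpha b_\alpha[x_\alpha]^q\equiv\mu\Lambda_q\pmod{p^n},\qquad\bar\Lambda_q=qc_q .$$
*Put $F=\prod_\alpha(1-x_\alpha^\sharp/T)^{b_\alpha}$. Then $L(F^{1/p^n})$ is the unramified extension of $L$ with residue field $\mathcal F$.*

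Let $\mathbf L$ be the completed algebraic closure of $L$, and let $B=\mathcal O_{\mathbf L}^\flat\supset A$. The absolute Galois group $G$ of $L$ acts on $W(B)$ and fixes $W(A)$. Consider the ideal
$$I=\bigcup_{c\in\mathfrak m_B}[c]\,W(B)=\Big\{\sum_i p^i[w_i]\ :\ \sup_i|w_i|<1\Big\}.$$
It is stable under $\varphi$ and $G$. The second description shows that
$$I\cap p^nW(B)=p^nI.\tag{6}$$
Define $\partial w=\xi w-\varphi(w)$. This additive operator on $W(B)$ preserves $I$, commutes with $G$, and satisfies
$$\partial(\mu_1y)=\mu\,(y-\varphi y).\tag{7}$$

Let $\nu\in W(A)$ be the sum of the first $n$ terms of the Teichmüller expansion of $\mu_1$. Then $\nu\in I$ and $\nu\equiv\mu_1\pmod{p^n}$. Since $\partial\mu_1=0$, (6) gives
$$\partial\nu=p^n\beta\qquad\text{for some }\beta\in I .$$
Recall that the Artin–Hasse series $\mathrm{AH}(X)=\exp\big(\sum_{j\ge0}X^{p^j}/p^j\big)$ has coefficients in $\mathbb Z_{(p)}$.

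**Lemma 6.** *There is a $G$-equivariant homomorphism $E:(I,+)\to1+\mathfrak m_{\mathbf L}$ such that:*

- *(a) $E([c])=\mathrm{AH}(c^\sharp)$ for $c\in\mathfrak m_B$;*
- *(b) $E(\partial w)=1$ for $w\in I$;*
- *(c) $E(\beta)$ is a primitive $p^n$-th root of unity.*

*Proof.* For $w=\sum p^i[w_i]\in W(B)$, put
$$E(w;X)=\exp\Big(\sum_{j\ge0}\theta(\varphi^jw)\frac{X^{p^j}}{p^j}\Big)=\prod_{i\ge0}\mathrm{AH}(w_i^\sharp X)^{p^i},$$
where the product converges coefficientwise. The first expression turns sums into products. The second shows that the coefficients lie in $\mathcal O_{\mathbf L}$.

Since $E([c]w;X)=E(w;c^\sharp X)$, the series attached to any element of $I$ converges at $X=1$. For $w\in I$, set $E(w)=E(w;1)$. This is an equivariant homomorphism satisfying (a).

We have $\theta(\xi)=0$, and $\theta(\varphi^j\xi)=p$ for $j\ge1$. Hence $E(\xi w;X)=E(\varphi w;X^p)$, which gives (b).

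By (b), $E(\beta)^{p^n}=1$. Write $\nu=[\pi]+p\nu'$ with $\nu'\in I$, and write $\xi=[\pi]^{p-1}+pv$. Since $\bar\xi=p$, we have $\bar v=1$, so $v$ is a unit. Now $\partial[\pi]=p[\pi]v$, so $p^{n-1}\beta=[\pi]v+\partial\nu'$. Therefore
$$E(\beta)^{p^{n-1}}=E(v;\pi^\sharp)\equiv1+\theta(v)\pi^\sharp\pmod{(\pi^\sharp)^2}.$$
This is not $1$, which proves (c). ∎

*Proof of Proposition 5.* We construct a $p^n$-th root and compute the action of $G$ on it.

**The root.** For a large integer $N\ge u_n$, put
$$\Sigma=\sum_{q\le N,\ p\nmid q}\frac1q\sum_\alpha b_\alpha[x_\alpha\tau]^q\in I,\qquad\Phi=\sum_{q\le N,\ p\nmid q}\frac1q\Lambda_q[\tau]^q,$$
where $\tau\in B$ is chosen with $\tau^\sharp=1/T$. By hypothesis, $\Sigma\equiv\mu\Phi$ and $\bar\Phi\equiv f$ modulo $p^n$.

The identity $(1-X)^{-1}=\prod_{p\nmid q}\mathrm{AH}(X^q)^{1/q}$ and Lemma 6(a) show that $E(\Sigma)$ lies in $L$ and tends to $F^{-1}$ as $N\to\infty$. Elements of $L$ close enough to $1$ are $p^n$-th powers. So we may fix $N$ such that $F\cdot E(\Sigma)$ is a $p^n$-th power in $L$.

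The map $1-\varphi$ is surjective on $B$, since $\operatorname{Frac}B$ is algebraically closed. Hence it is surjective on $W_n(B)$, where its kernel is $\mathbb Z/p^n$. Choose $y\in W(B)$ with $y-\varphi y\equiv\Phi\pmod{p^n}$. By (7), $\Sigma\equiv\partial(\nu y)\pmod{p^n}$. By (6),
$$\Sigma=\partial(\nu y)+p^nw\qquad\text{for some }w\in I.\tag{8}$$
Thus $E(w)^{p^n}=E(\Sigma)$, and $L(F^{1/p^n})=L(E(w))$.

**The Galois action.** Let $\sigma\in G$. Then $\sigma\tau=\varepsilon^a\tau$ for some $a\in\mathbb Z_p$. Each element $[\varepsilon^{aq}]-1=(1+\mu)^{aq}-1$ is divisible by $\mu$. Hence $\sigma\Sigma-\Sigma=\mu\Sigma'$ with $\Sigma'\in I$.

If $\Sigma'\in[c]W(B)$ with $c\in\mathfrak m_B$, then $\varphi^j\Sigma'\in[c]^{p^j}W(B)$. So $\Delta=\sum_{j\ge0}\varphi^j\Sigma'$ converges to an element of $I$, and $\Delta-\varphi\Delta=\Sigma'$. By (7),
$$\sigma\Sigma-\Sigma=\partial(\mu_1\Delta).$$
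Applying $\sigma-1$ to (8) now gives
$$\partial r=p^n(w-\sigma w),\qquad\text{where }\ r=\nu(\sigma y-y)-\mu_1\Delta\in I.\tag{9}$$

Put $\delta=\sigma y-y-\Delta$, so that $r\equiv\mu_1\delta\pmod{p^n}$. By (7) and (9), $\mu(\delta-\varphi\delta)\equiv0\pmod{p^n}$. Hence $\delta$ is fixed by $\varphi$ modulo $p^n$, so it is congruent to an integer $\chi$. Since $\bar\Delta=0$,
$$\sigma\bar y-\bar y\equiv\chi\pmod{p^n}.$$
By (6), $r=\chi\nu+p^nr'$ with $r'\in I$. Substituting this in (9) and cancelling $p^n$ gives $w-\sigma w=\chi\beta+\partial r'$. Therefore
$$E(w)/\sigma E(w)=E(\beta)^{\chi}.$$

By Lemma 6(c), $\sigma$ fixes $E(w)$ if and only if it fixes $\bar y\bmod p^n$. Since $\bar y-\varphi\bar y\equiv f\pmod{p^n}$, the coordinates of $\bar y\bmod p^n$ generate $\mathcal F$ over $k(t)$. So the stabilizer of $E(w)$ is the subgroup of $G$ that defines the unramified extension with residue field $\mathcal F$. ∎

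## 6. Proof of Theorem 1

Take $x_j,a_j,\Lambda$ as in Proposition 2, and choose integers $b_{j,\zeta}\equiv\zeta a_j\pmod{p^n}$. Comparing coefficients of $t^{-q-1}$ gives
$$\sum_{j,\zeta}b_{j,\zeta}\,[\zeta x_j]^q\equiv\mu\Lambda_q\pmod{p^n}\qquad(q\ge0).$$
For $p\nmid q$ we have $\bar\Lambda_q=\lambda_q=qc_q$, so Proposition 5 applies to the family $(\zeta x_j)$. For $q=0$, mapping the congruence to $W(k)$ gives
$$\sum_{j,\zeta} b_{j,\zeta}\equiv0\pmod{p^n}.\tag{10}$$

**Descent to a discretely valued field.** Choose $\tilde x_j\in\mathbf C$, algebraic over $W(k)[1/p]$, so close to $x_j^\sharp$ that each $(T-\zeta\tilde x_j)/(T-\zeta x_j^\sharp)$ is a $p^n$-th power in $L$. Put
$$\tilde F=\prod_{j,\zeta}(T-\zeta\tilde x_j)^{b_{j,\zeta}}.$$
By (10) and Proposition 5, $L(\tilde F^{1/p^n})/L$ is unramified with residue field $\mathcal F$.

Let $K$ be a finite extension of $W(k)[1/p]$ containing $\zeta_{p^n}$ and the $\tilde x_j$. Let $L_K$ be the Gauss completion of $K(T)$. The unramified extension of $L_K$ with residue field $\mathcal F$ has the form $L_K(U^{1/p^n})$ with $U\in L_K$. By Kummer theory, $\tilde FU^a$ has a $p^n$-th root in $L$ for some $a$ prime to $p$.

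Approximate this root closely by $\gamma\in\bar K(T)$, which is possible because $\bar K(T)$ is dense in $L$. Enlarge $K$ so that $\gamma\in K(T)$. Then $\tilde FU^a\gamma^{-p^n}$ is close to $1$, so it is a $p^n$-th power in $L_K$. Thus $L_K(\tilde F^{1/p^n})/L_K$ is unramified with residue field $\mathcal F$. Let $R$ be the valuation ring of $K$.

**The Galois group.** Put $S=T^m$ and $\mathcal K=K(T,\tilde F^{1/p^n})$. By the choice of the exponents, $\tilde F(\zeta T)$ equals $\tilde F(T)^{\zeta\bmod p^n}$ up to a $p^n$-th power in $K(T)$. So $\mathcal K/K(S)$ is Galois, of degree $mp^n$.

The Gauss valuation of $K(S)$ has an extension to $\mathcal K$ with residue field $\mathcal F$, which is separable of the full degree $mp^n$ over $k(s)$. This extension of the valuation is therefore unique and unramified, and
$$\operatorname{Gal}(\mathcal K/K(S))=\operatorname{Gal}(\mathcal F/k(s))=\operatorname{Gal}\big(k((z))/k((s))\big)=\Gamma .$$

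**Good reduction.** Let $\mathcal Y$ be the normalization in $\mathcal K$ of $\mathbb P^1_R$, with coordinate $S$. It is a flat projective $R$-curve with an action of $\Gamma$. By the preceding paragraph, its special fibre $\mathcal Y_k$ is irreducible and generically reduced. It has no embedded points, because $\mathcal Y$ is normal. So $\mathcal Y_k$ is integral, with function field $\mathcal F$. Flatness gives
$$g(\mathcal Y_K)=p_a(\mathcal Y_k)\ge g(\mathcal F),\tag{11}$$
with equality if and only if $\mathcal Y_k$ is smooth.

For a $\mathbb Z/p^n$-cover of the projective line, the Riemann–Hurwitz and conductor–discriminant formulas give
$$2g-2=-2p^n+\sum_{i=1}^n(p^i-p^{i-1})\,\mathfrak f_i ,$$
where $\mathfrak f_i$ is the degree of the conductor of a character of order $p^i$. For $\mathcal F/k(t)$ we have $\mathfrak f_i=u_i+1$.

For $\mathcal K/K(T)$, $\mathfrak f_i$ is the number of branch points of $K(T,\tilde F^{1/p^i})/K(T)$. By (10), $\infty$ is not a branch point. Since $p^i\mid b_{j,\zeta}$ for $j>d_i$, the branch points are among the $\zeta\tilde x_j$ with $j\le d_i$. So here
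$$\mathfrak f_i\le md_i=u_i+1 .$$
Hence $g(\mathcal Y_K)\le g(\mathcal F)$. By (11), $\mathcal Y$ is smooth over $R$.

There is a unique point of $\mathcal Y_k$ above $s=0$. The completed local ring of $\mathcal Y$ at this point is a power series ring $R[[Z]]$. The group $\Gamma$ acts on it with ring of invariants $R[[S]]$, and its reduction is the given extension $k[[z]]/k[[s]]$ with its $\Gamma$-action. This is the required lift. ∎
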